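\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb, a4wide}

\title[Polynomial maps and their multipliers of one period]{The Moduli Space of Polynomial Maps and Their Multipliers of One Period: A Bound Independent of the Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F10; Secondary 37P30, 37P45}
\keywords{complex dynamics, multipliers, moduli space of polynomial maps, isospectral polynomials, equidistribution}

\theoremstyle{plain}
\newtheorem{mtheorem}{Theorem}
\newtheorem{mcorollary}[mtheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
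\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\sqrt{-1}\,}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\MP}{\mathrm{MP}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\ep}{\varepsilon}

\begin{document}

\begin{abstract}
We consider the moduli space $\MP_d$ of complex polynomials of degree $d\ge2$ and the map $\Phi_{d,n}$ which records the multipliers at the fixed points of the $n$-th iterate. We prove that there is an absolute constant $N$ with the following property. If two non-exceptional polynomials have the same image under $\Phi_{d,n}$ for a single $n\ge N$, then their quotients by rotational symmetry are related by transformations $A\circ B\mapsto B\circ A$. No genericity is assumed. We deduce that two polynomials have the same multipliers for the periods $N,\dots,N+d-2$ if and only if they are themselves related by such transformations. In particular, these periods determine every polynomial of prime degree. The resulting bound $d+O(1)$ for the periods needed to determine the whole multiplier spectrum is asymptotically attained.
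\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the question behind Sugiyama's papers~\cite{S1},~\cite{S2}: which polynomials have the same multipliers?

We begin with the setting. Let $\MP_d$ be the space of affine conjugacy classes of complex polynomials of degree $d\ge 2$. For $n\ge1$, let
\[
 \Phi_{d,n}:\MP_d\to\C^{d^n}/\mathfrak{S}_{d^n}
\]
send $f$ to the unordered collection of the multipliers at the fixed points of its $n$-th iterate $f^n$. A general fiber of $\Phi_{d,1}$ has $(d-2)!$ points (Fujimura~\cite{Fu}). Sugiyama counted every fiber, general or not, in which no fixed point is multiple.

For higher periods, most of what is known concerns general fibers. McMullen~\cite{Mc} proved that all the multipliers together determine a rational map up to finitely many choices, apart from the flexible Latt\`es maps. Ji and Xie~\cite{JX} proved that they determine a general rational map, and also a general polynomial (see also~\cite{Z1},~\cite{JXZ}). Huguin~\cite{Hu} showed that $(\Phi_{d,1},\Phi_{d,2})$ is finite and birational onto its image, which settled a conjecture of Hutz and Tepper~\cite{HT}. Zhang~\cite{Z2} extended the birationality to rational maps.

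Special fibers can have several points, because $A\circ B$ and $B\circ A$ have the same multipliers. Pakovich~\cite{P2} asked whether this construction accounts for all such coincidences outside the Latt\`es maps. The result closest to ours is due to Zhang~\cite{Z1}. He showed that, apart from isolated exceptions, polynomials with the same multipliers of \emph{all} periods are, up to iteration, related by this construction or by Ritt moves. By Noetherianity, finitely many periods carry all the information in each degree, but that argument does not say how many.

In this paper we treat \emph{every} fiber, and we bound the periods. One period, which \emph{does not depend on the degree}, determines a polynomial up to the construction above and rotational symmetry (see Theorem~\ref{thm1}). The periods up to $d+O(1)$ remove the ambiguity caused by symmetry (see Theorem~\ref{thm2}). This answers Pakovich's question for polynomials, with an asymptotically optimal bound on the periods (see Corollary~\ref{cor3}).

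The paper has seven sections. Sections~\ref{sec2} and~\ref{sec3} state the main results. In Sections~\ref{sec4} and~\ref{sec5} we derive Theorems~\ref{thm1} and~\ref{thm2} from Proposition~\ref{key}, whose proof in Sections~\ref{sec6} and~\ref{sec7} is the main part of the paper. The idea is to pair periodic points $x$ of $f$ with periodic points $y$ of $g$ having the same multiplier. Unless many pairs lie on a curve of small degree, the product formula makes the points of the two orbits nearly independent. This contradicts $\prod_if'(f^i(x))=\prod_jg'(g^j(y))$. Every loss in the argument is polynomial in $nd$, whereas there are about $d^n$ pairs. This is why an absolute $n$ suffices.

\section{Main result 1}\label{sec2}

In this section, we consider one period at a time. We start with the notation.

We write $f^n$ for an iterate and $f(z)^n$ for a power. Let $\MC_d$ be the set of monic centered polynomials of degree $d$, and let $K(f)$ be the filled Julia set of $f$. For $x$ in the set $\Fix(f^n)\subset\C$ of fixed points of $f^n$, we put $\lambda_f(x):=(f^n)'(x)$. Thus $\Phi_{d,n}(f)$ consists of the numbers $\lambda_f(x)$, each $x$ being counted with its multiplicity. Let $T_d$ be the Chebyshev polynomial, $T_d(w+w^{-1})=w^d+w^{-d}$. A polynomial is \emph{exceptional} if it is conjugate to $z^d$ or to $\pm T_d$.

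\begin{definition}
We denote by $\sim$ the equivalence relation generated by $A\circ B\sim B\circ A$, where $A$ and $B$ are non-constant polynomials.
\end{definition}

Conjugate polynomials are equivalent, and an indecomposable polynomial is equivalent only to its conjugates. If $f\sim g$, then $\Phi_{d,n}(f)=\Phi_{d,n}(g)$ for all $n$ (see~\cite[Lemma~2.1]{P2}).

\begin{definition}
For a non-exceptional $f\in\MC_d$, let $m(f)$ be the largest integer $m$ prime to $d$ such that $f(z)=z^sP(z^m)$ for some $s\ge0$ and some polynomial $P$. With this $m$, we put
\[
 \hat f(z):=z^sP(z)^m,\qquad\text{so that}\qquad \hat f(z^m)=f(z)^m .
\]
The number $m(f)$ and the conjugacy class of $\hat f$ depend only on the conjugacy class of $f$.
\end{definition}

Our first result is the following.

\begin{mtheorem}\label{thm1}
There is an absolute constant $N$ with the following property. Let $d\ge2$ and $f,g\in\MP_d$, and suppose that $\Phi_{d,n}(f)=\Phi_{d,n}(g)$ for one integer $n\ge N$. Then either both $f$ and $g$ are exceptional, or neither is exceptional and
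\[
 \hat f\sim\hat g .
\]
\end{mtheorem}

Theorem~\ref{thm1} is proved in Section~\ref{sec4}. We have not computed $N$; the proof gives a large value. The passage to $\hat f$ and $\hat g$ is necessary, as the next example shows. The relation between such pairs and multipliers along arithmetic progressions is also studied in~\cite{Z1}.

\begin{example}\label{ex}
Let $m=m(f)\ge2$ be prime to $d^n-1$. Then $\Phi_{d,n}(f)=\Phi_{d,n}(\hat f)$. Indeed, $s\equiv d\pmod m$ gives $s\ge2$, so $0$ has multiplier $0$ for both maps. If $w\ne0$ is fixed by $\hat f^n$, then $f^n$ preserves the set of $m$-th roots of $w$. It fixes exactly one of them, since $f^n(\zeta z)=\zeta^{d^n}f^n(z)$ for $\zeta^m=1$. Near that root, $z^m$ conjugates $f^n$ to $\hat f^n$.
\end{example}

\section{Main result 2}\label{sec3}

In this section, we use several periods together. Let $N$ be as in Theorem~\ref{thm1}, and large enough for Proposition~\ref{curve} below.

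\begin{mtheorem}\label{thm2}
For $d\ge2$ and $f,g\in\MP_d$, the following conditions are equivalent.
\begin{enumerate}
\item $\Phi_{d,n}(f)=\Phi_{d,n}(g)$ for $d-1$ consecutive integers $n\ge N$.
\item $\Phi_{d,n}(f)=\Phi_{d,n}(g)$ for all $n\ge1$.
\item $f\sim g$.
\end{enumerate}
\end{mtheorem}

Theorem~\ref{thm2} is proved in Section~\ref{sec5}. Let $\nu(d)$ be the least $\nu$ such that, on $\MP_d$, agreement of $\Phi_{d,n}$ for $n\le\nu$ implies agreement for all $n$. The two theorems give the following.

\begin{mcorollary}\label{cor3}
\begin{enumerate}
\item Every indecomposable polynomial $f$, and in particular every polynomial of prime degree, is determined up to conjugacy by $\Phi_{d,n}(f)$ for $N\le n\le N+d-2$.
\item Suppose moreover that $f$ is not conjugate to $z^sP(z^m)$ or to $z^sP(z)^m$ with $m\ge2$ prime to $s$. Then $f$ is determined up to conjugacy by $\Phi_{d,n}(f)$ for any one $n\ge N$.
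\item We have $\nu(d)\le d+N-2$ and $\limsup_{d\to\infty}\nu(d)/d=1$.
\end{enumerate}
\end{mcorollary}

\begin{proof}
Assertion (1) and the inequality in (3) follow from Theorem~\ref{thm2}.

In (2), the only exceptional possibility is $T_2$, which is distinguished from $z^2$ by the multiplier $0$. Otherwise $\hat f=f$, and $\Phi_{d,n}(g)=\Phi_{d,n}(f)$ makes $\hat g$ conjugate to $f$. This forces $m(g)=1$, that is, $g=\hat g$.

Finally, let $p$ be an odd prime and $s$ its least primitive root, so that $s=o(p)$ by Vinogradov's theorem. Put $d=p+s$ and $f=z^s(z^p+1)$. By Example~\ref{ex}, $f$ and $\hat f$ have the same multipliers for $n\le p-2$. They are not equivalent by Lemma~\ref{semi}, since $m(f)=p$ and $m(\hat f)=1$. Hence $\nu(d)\ge p-1$.
\end{proof}

\section{Proof of Theorem~\ref{thm1}}\label{sec4}

From now on we put
\[
 Q:=nd .
\]
All implied constants are absolute, and $n$ is assumed to exceed a sufficiently large absolute constant. Thus any fixed power of $Q$ is smaller than any fixed positive power of $d^n$, uniformly in $d\ge2$.

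Each superattracting cycle contains a critical point, and so does each cycle of parabolic basins. Hence
\begin{equation}\label{few}
 \text{at most $3Q$ fixed points of $f^n$, counted with multiplicity, have multiplier $0$ or $1$.}
\end{equation}
For $x\in\Fix(f^n)$ and $y\in\Fix(g^n)$, we write $x_i=f^i(x)$ and $y_j=g^j(y)$, with indices modulo $n$.

\begin{definition}
A \emph{matching} is a set $\MM\subset\Fix(f^n)\times\Fix(g^n)$ on which both projections are injective, and such that $\lambda_f(x)=\lambda_g(y)\ne0$ for all $(x,y)\in\MM$.

Let $\mathcal{P}_D$ be the space of polynomials in two variables of degree less than $D$ in each. A finite set $Z\subset\C^2$ is \emph{$D$-generic} if every non-zero element of $\mathcal{P}_D$ vanishes at no more than $\#Z/D$ points of $Z$. A matching is \emph{left $D$-free} if $\{(x,y_j)\mid(x,y)\in\MM\}$ is $D$-generic for every $j$. It is \emph{right $D$-free} if $\{(x_i,y)\mid(x,y)\in\MM\}$ is $D$-generic for every $i$.
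\end{definition}

Everything rests on the following proposition, which is proved in Sections~\ref{sec6} and~\ref{sec7}.

\begin{proposition}\label{key}
There is an absolute integer $a_0$ such that the following holds for large $n$, with $D=Q^{a_0}$. Let $f,g\in\MC_d$ satisfy $\Phi_{d,n}(f)=\Phi_{d,n}(g)$. Suppose that there are a left $D$-free matching and a right $D$-free matching, each with at least $d^{3n/5}$ elements. Then $f$ and $g$ are exceptional.
\end{proposition}

By an \emph{invariant curve} for $(f^n,g^n)$ we mean an irreducible curve in $\C^2$ which is neither horizontal nor vertical and is mapped onto itself by $(f^n,g^n)$.

\begin{proposition}\label{curve}
Admit Proposition~\ref{key}, and let $n$ be large. Suppose that $\Phi_{d,n}(f)=\Phi_{d,n}(g)$ and that $f,g$ are not both exceptional. Then every matching $\MM$ with $\#\MM\ge d^{2n/3}$ contains a pair $(x,y)$ such that some $(x_i,y_j)$ lies on an invariant curve for $(f^n,g^n)$.
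\end{proposition}

\begin{proof}
We may assume $f,g\in\MC_d$. Put $k=\#\MM$ and $Z_{ij}=\{(x_i,y_j)\mid(x,y)\in\MM\}$. We successively choose curves defined by elements of $\mathcal{P}_D$, each containing more than $k/(2nD)$ points of some $Z_{ij}$ that are not on the earlier curves. The process stops after at most $2n^3D$ steps. The union $\Gamma$ of the chosen curves has degree at most $\Delta:=2n^3D^2$ in each variable.

Let $\MM_i$ be the set of $(x,y)\in\MM$ with $(x_i,y_j)\notin\Gamma$ for all $j$. If $\#\MM_i\ge k/(2n)$, then $\{(x_i,y)\mid(x,y)\in\MM_i\}$ is a left $D$-free matching with at least $d^{3n/5}$ elements. The same argument applies with $f$ and $g$ exchanged. By Proposition~\ref{key}, we may therefore assume, after such an exchange, that $\#\MM_i<k/(2n)$ for all $i$. Then at least $k/2$ pairs have the following property: for every $i$, there are an index $j(i)$ and a component $C_i$ of $\Gamma$ with $(x_i,y_{j(i)})\in C_i$.

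Write $C^{(a,b)}$ for the image of a curve $C$ under $(f^a,g^b)$, and $b^\pm=\max(\pm b,0)$. We discard $(x,y)$ if some $(x_i,y_j)$ lies on a horizontal or vertical component of $\Gamma$. We also discard it if some $(x_i,y_j)$ lies on two distinct curves $C^{(1,b^+)}$ and $C'^{(0,b^-)}$, where $C,C'$ are components of $\Gamma$ and $|b|\le n/2$. Two such curves meet in at most $2\Delta^2d^{n/2+1}$ points. Hence only $Q^{O(1)}d^{n/2}<k/2$ pairs are discarded.

Take a remaining pair with the property above, and choose $b_i\equiv j(i+1)-j(i)$ with $|b_i|\le n/2$. The point $(x_{i+1},y_{j(i)+b_i^+})$ lies on both $C_i^{(1,b_i^+)}$ and $C_{i+1}^{(0,b_i^-)}$, so these curves coincide. Going once around the cycle, we obtain
\[
 C_0^{(n,B^+)}=C_0^{(0,B^-)},\qquad B^\pm:=\textstyle\sum_ib_i^\pm .
\]
Passing from $C$ to $C^{(a,b)}$ multiplies the ratio of the degrees of the two projections by $d^{a-b}$. Hence $B^+=B^-+n$. So $C_0^{(0,B^-)}$ is an invariant curve, and it contains $(x_0,y_{j(0)+B^-})$.
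\end{proof}

We next collect known results. Let $\Sigma(f)$ be the group of affine maps preserving $K(f)$.

\begin{theorem}\label{known}
Let $f,g,A,B$ be polynomials of degree at least two, with $f$ and $g$ non-exceptional, and let $X$ be a non-constant polynomial.
\begin{enumerate}
\item {\rm(Beardon~\cite{Be})} $\Sigma(f)$ is finite cyclic. It consists of the affine maps $\sigma$ of finite order with $f\circ\sigma=\sigma^{\deg f}\circ f$. These fix $0$ if $f$ is centered.
\item {\rm(Schmidt--Steinmetz~\cite{SS})} There is a polynomial $u$ such that the polynomials with filled Julia set $K(f)$ are the $\sigma\circ u^j$ with $\sigma\in\Sigma(f)$ and $j\ge1$.
\item {\rm(\cite[Theorems~1.1 and~4.4]{P1})} If $A\circ X=X\circ B$, then $X^{-1}(K(A))=K(B)$, and $A$ is exceptional if and only if $B$ is. If $X^{-1}(K)=K(B)$ for a compact set $K$, then there is a polynomial $A'$ with $A'\circ X=X\circ B$ and $K(A')=K$.
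\item {\rm(Engstrom; see~\cite[Theorem~2.3]{P1})} If $P_1\circ X_1=P_2\circ X_2$ for non-constant polynomials, then $X_1$ and $X_2$ have a common right compositional factor of degree $\gcd(\deg X_1,\deg X_2)$.
\item {\rm(Inou; see~\cite[Theorem~2.4]{P1})} If $f\circ X=X\circ g$ and $k=\deg X$ is prime to $\deg f$, then $f=z^sP(z)^k$, $X=z^k$ and $g=z^sP(z^k)$ in suitable affine coordinates.
\item {\rm(Medvedev--Scanlon~\cite{MS}; \cite[Theorem~1.4]{P1})} An invariant curve for $(f,g)$ has an equation $X_1(x)=X_2(y)$, where $t\circ X_1=X_1\circ f$ and $t\circ X_2=X_2\circ g$ for some polynomials $X_1,X_2,t$. If $f=g$, it has an equation $y=p(x)$ or $x=p(y)$, where $p$ commutes with $f$.
\end{enumerate}
\end{theorem}

By (1), $m(f)$ is the prime-to-$d$ part of $\#\Sigma(f)$. We call $p$ a \emph{power point} of a polynomial $A$ of degree $d$ if $A(z+p)-p=z^sP(z)^k$ for some $k\ge2$ prime to $d$. We may take $P(0)\ne0$, and we have $s\ge1$ because $s\equiv d\pmod k$.

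\begin{lemma}\label{semi}
Let $A,B$ be non-exceptional of degree $d$. Then $A$ has at most one power point, and $m(A)$ is invariant under $\sim$. Suppose that $A\circ X=X\circ B$, and let $k$ be the prime-to-$d$ part of $\deg X$. Then $X=X_0\circ W$ with $\deg X_0=k$ and $A\circ X_0=X_0\circ B'$ for some $B'\sim B$. Moreover, $m(B)=k\,m(A)$. In particular, $m(\hat A)=1$.
\end{lemma}

\begin{proof}
The total ramification over a power point is at least $s-1+(d-s)(1-1/k)\ge(d-1)/2$. If there are two power points, equality holds for both. Then both are unramified fixed points and all their other preimages are double. This makes $A$ exceptional by~\cite[Lemma~4.1]{P1}.

Let $\sigma\in\Sigma(P_1\circ P_2)$ have order $m$ prime to $d=\deg(P_1\circ P_2)$. By Theorem~\ref{known}(4), there is an affine $\sigma'$ with $P_2\circ\sigma=\sigma'\circ P_2$ and $P_1\circ\sigma'=\sigma^d\circ P_1$. Then $\sigma'$ has order $m$ and lies in $\Sigma(P_2\circ P_1)$. This proves the invariance.

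If $\gcd(\deg X,d)>1$, then Theorem~\ref{known}(4) gives $X=X_1\circ W_1$ and $B=B_1\circ W_1$ with $\deg W_1>1$, and hence $A\circ X_1=X_1\circ(W_1\circ B_1)$. Repeating this, we obtain $X_0$ and $B'$.

If $k=1$, we are done. Otherwise we may assume $A=z^sP(z)^k$ and $B'=z^sP(z^k)$ with $P(0)\ne0$. Let $\sigma\in\Sigma(A)$ have order $m=m(A)$. All points of the $\sigma$-orbit of $0$ have the same ramification. So $\sigma(0)\ne0$ would force $m=2$. In that case $\sigma$ would commute with $A$, and $\sigma(0)$ would be a second power point. Hence $\sigma(0)=0$, so $P$ is a polynomial in $z^m$ and $km\mid m(B')$. Conversely, if $m(B')=km'$, then $P$ is a polynomial in $z^{m'}$, and $m'\mid m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
Suppose that $f,g\in\MC_d$ are not both exceptional. By~\eqref{few}, there is a matching with at least $d^n-3Q$ elements. So Proposition~\ref{curve} gives an invariant curve $C$ for $(f^n,g^n)$.

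The induced self-map $h$ of the smooth projective model of $C$ has degree $d^n$, and the points at infinity form a completely invariant finite set. Hence the model is $\mathbb{P}^1$, and there are one or two such points. If there were two, $h$ would be conjugate to $z^{\pm d^n}$, and its quotients $f^n,g^n$ would be exceptional (see~\cite{Mi}). So $h$ and both projections are polynomials. By Theorem~\ref{known}(3), neither $f$ nor $g$ is exceptional.

The image of $C$ under $(x^{m(f)},y^{m(g)})$ is an invariant curve for $(\hat f^n,\hat g^n)$. Take $X_1,X_2,t$ for this curve as in Theorem~\ref{known}(6). By Theorem~\ref{known}(3), there are polynomials $A_1,A_2$ with
\[
 A_1\circ X_1=X_1\circ\hat f,\qquad A_2\circ X_2=X_2\circ\hat g,\qquad K(A_1)=K(A_2)=K(t).
\]
Since $m(\hat f)=m(\hat g)=1$, Lemma~\ref{semi} gives $\hat f\sim A_1$, $\hat g\sim A_2$ and $m(A_1)=1$. By Theorem~\ref{known}(2), $A_2=\sigma\circ A_1$ with $\sigma\in\Sigma(A_1)$. As $d-1$ is prime to $\#\Sigma(A_1)$, we can write $\sigma=\rho^{d-1}$ with $\rho\in\Sigma(A_1)$. Then $A_2=\rho^{-1}\circ A_1\circ\rho$, and so $\hat f\sim\hat g$.
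\end{proof}

\section{Proof of Theorem~\ref{thm2}}\label{sec5}

In this section, we prove that (1) implies (3). The implications from (3) to (2) and from (2) to (1) are already clear.

Among exceptional polynomials, only $z^d$ has the multiplier $0$. For even $d$, $T_d$ and $-T_d$ are conjugate. For odd $d$, one of the given periods $n$ is odd, and then only $T_d$ has the multiplier $d^{2n}$. So by Theorem~\ref{thm1} we may assume that $f,g$ are non-exceptional and that $t:=\hat f\sim\hat g$.

Put $m_f=m(f)$, $m_g=m(g)$ and $L=\mathrm{lcm}(m_f,m_g)$, and note that $m_f,m_g\le d-1$. We may assume $L>1$. Equivalent polynomials are semiconjugate, so $g$ is semiconjugate to $t$. By Lemma~\ref{semi} and Theorem~\ref{known}(5), after changing coordinates and replacing $g$ by an equivalent polynomial, we have
\[
 t(z)=z^sP(z)^L,\qquad f(z)^{m_f}=t(z^{m_f}),\qquad g(z)^{m_g}=t(z^{m_g}).
\]

Take $u$ for $t$ as in Theorem~\ref{known}(2), and put $k=\deg u$ and $d=k^r$. Every prime factor of $\#\Sigma(t)$ divides $k$, and $(\sigma\circ u)^r=\sigma^{1+k+\dots+k^{r-1}}\circ u^r$ for $\sigma\in\Sigma(t)$. So we may choose $u$ with $u^r=t$. Polynomials commuting with $t^n$ have the form $\sigma\circ u^j$ with $j\ge0$, and commutation means $\sigma^{d^n}=\sigma$, that is, $\sigma=\mathrm{id}$. Hence the invariant curves for $(t^n,t^n)$ are the graphs of the $u^j$ and their transposes.

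The polynomial $u(z^L)$ semiconjugates $z^sP(z^L)$ to $t$. By Lemma~\ref{semi} and Theorem~\ref{known}(5), we have $u(z^L)=W(z)^L$ for a polynomial $W$. Put $\zeta=e^{2\pi\I/L}$. Then $W(\zeta z)=\zeta^kW(z)$, and there are integers $\tau_f,\tau_g$ with
\[
 f(z^{L/m_f})=\bigl(\zeta^{\tau_f}W^r(z)\bigr)^{L/m_f},\qquad
 g(z^{L/m_g})=\bigl(\zeta^{\tau_g}W^r(z)\bigr)^{L/m_g}.
\]
We put $S_n=1+d+\dots+d^{n-1}$.

\begin{lemma}\label{hol}
Let $n\ge N$ and $\Phi_{d,n}(f)=\Phi_{d,n}(g)$. If $a+S_n\tau_f\equiv0\pmod{m_f}$, then there is $j\ge0$ with
\[
 k^ja+S_n\tau_g\equiv0\pmod{\gcd(m_g,d^n-1)} .
\]
\end{lemma}

\begin{proof}
For $z\ne0$ with $z^L\in\Fix(t^n)$, define $\alpha(z)\in\Z/L\Z$ by $W^{rn}(z)=\zeta^{\alpha(z)}z$. Then
\[
 \alpha(W(z))=k\alpha(z),\qquad\alpha(\zeta z)=\alpha(z)+d^n-1 .
\]
Moreover, $z^{L/m_f}$ is fixed by $f^n$ if and only if $\alpha(z)+S_n\tau_f\equiv0\pmod{m_f}$, and likewise for $g$.

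The polynomial $W^{rn}(z)-\zeta^az$ has degree $d^n$ and divides $t^n(z^L)-z^L$. By~\eqref{few}, it has at least $d^n-L(3Q+1)$ distinct non-zero roots $z$ with $\lambda_t(z^L)\ne0,1$. The corresponding points $x=z^{L/m_f}$ are simple fixed points of $f^n$. Since $L\le d^2$, at least $d^{2n/3}$ of them can be matched with non-zero points $y\in\Fix(g^n)$.

Apply Proposition~\ref{curve}, and map the resulting curve by $(x^{m_f},y^{m_g})$. We find a matched pair for which $x^{m_f}$ and $y^{m_g}$ lie in the same cycle of $u$. Thus $y^{m_g}=W^j(z)^L$ for some $j$. If $y=z'^{L/m_g}$, then $\alpha(z')\equiv k^ja$ modulo $\gcd(L,d^n-1)$, and the lemma follows.
\end{proof}

Since $S_0=0$ and $S_{n+1}=dS_n+1$, the sequence $S_n$ is purely periodic modulo $m_g$, with period at most $m_g\le d-1$. So one of the given periods satisfies $m_g\mid S_n$, and hence $m_g\mid d^n-1$. For this $n$, Lemma~\ref{hol} says that $m_g$ divides every element of a residue class modulo $m_f$. Therefore $m_g\mid m_f$. By symmetry $m_f=m_g=L$, so that
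\[
 f=\zeta^{\tau_f}W^r,\qquad g=\zeta^{\tau_g}W^r .
\]
Next take a given period $n\equiv1\pmod{d-1}$, and $a=-S_n\tau_f$. Then $S_n\equiv1\pmod{d-1}$, and Lemma~\ref{hol} gives $\tau_g\equiv k^j\tau_f$ modulo $\gcd(L,d-1)$. Exchanging the factors of $(\zeta^\tau W^{r-1})\circ W$ replaces $\tau$ by $k\tau$, and conjugation by $\zeta z$ replaces $\tau$ by $\tau+d-1$. Hence $f\sim g$, which completes the proof of Theorem~\ref{thm2}.

\section{Proof of Proposition~\ref{key}: the arithmetic part}\label{sec6}

In this section, we reduce Proposition~\ref{key} to a statement about one pair of complex polynomials.

Let $f\in\MC_d$, let $G=G_f$ be its Green function, and let $\mu=\mu_f$ be its equilibrium measure. Let $M$ be an upper bound for $G$ on the critical points. The inverse B\"ottcher coordinate gives a function
\[
 \Psi(t)=\Psi_f(t)=e^t+\sum_{k\ge1}\psi_ke^{-kt}\qquad(\re t>M)
\]
with $f(\Psi(t))=\Psi(dt)$ and $G(\Psi(t))=\re t$. Let $\vartheta$ be uniformly distributed in $[0,2\pi]$. For $s>M$, the set $E_s=\{G\le s\}$ is a continuum of capacity $e^s$, and its equilibrium measure $\mu_s$ is the law of $\Psi(s+\I\vartheta)$. The area theorem and Beurling's estimate (see~\cite{GM}) give
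\begin{gather}
 E_s\subset\{|z|\le2e^s\},\label{koebe}\\
 G(z)\le s+O\bigl(\mathrm{dist}(z,E_s)^{1/2}\bigr),\qquad\mu_s(\{|z-p|\le r\})=O(r^{1/2}),\label{beur}\\
 \|\Psi(s+\I\vartheta)-\Psi(s'+\I\vartheta)\|_{L^2}=O(s^{1/2})\qquad(M<s'\le s\le1).\label{area}
\end{gather}

\begin{definition}\label{indep}
Let $f,g\in\MC_d$, let $\omega\le1/Q$, and suppose that $M\le\omega^4$ for both polynomials. Put $\ep=\omega^2$,
\[
 \xi_i=\Psi_f(\ep+\I d^{n+i}\vartheta)\quad(-n/2<i\le n/2),\qquad\xi'=\Psi_g(\ep+\I\vartheta).
\]
We write $\E$ for the mean over $\vartheta$, and $\E_Z$ for the mean over a finite set $Z$. A matching $\MM$ is \emph{left $\omega$-independent} if $\#\MM\ge1/\omega$ and
\begin{align}
 \bigl|\E_\MM\,\theta(x_0)\theta'(y_j)-\E\,\theta(\xi_0)\cdot\E\,\theta'(\xi')\bigr|&\le Q\omega,\label{E1}\\
 \bigl|\E_\MM\,\theta(x_0)\theta'(x_i)-\E\,\theta(\xi_0)\theta'(\xi_i)\bigr|&\le Q\omega\label{E2}
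\end{align}
for $-n/2<i,j\le n/2$ and all $1$-Lipschitz functions $\theta,\theta':\{|z|\le6\}\to[-1,1]$. Right $\omega$-independence is defined by exchanging $f$ and $g$.
\end{definition}

\begin{proposition}\label{analytic}
There is an absolute integer $a$ such that the following holds for large $n$, with $\omega=Q^{-a}$. Let $f,g$ be as in Definition~\ref{indep}, with $\Phi_{d,n}(f)=\Phi_{d,n}(g)$. If there are a left $\omega$-independent matching and a right $\omega$-independent matching, then $f$ and $g$ are exceptional.
\end{proposition}

We admit Proposition~\ref{analytic} until Section~\ref{sec7}, and put
\[
 \tau=\omega^6,\qquad D_1=\tau^{-100},\qquad b=1200a+1,\qquad D=Q^{2b+16}.
\]
Suppose that $f,g$ and two matchings form a counterexample to Proposition~\ref{key} for this $D$. Being a counterexample is expressed by finitely many equalities and inequations over $\mathbb{Q}$ in the coefficients and the periodic points. Indeed, $\MC_d$ has finitely many exceptional elements, and genericity is the non-vanishing of certain minors. By the Nullstellensatz, we may assume that the coefficients, zeros and critical points of $f,g$ and the fixed points of $f^n,g^n$ lie in a number field $\mathbb{K}$.

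\subsection{Heights}
We write $\int a_v$ for $\sum_v[\mathbb{K}_v:\mathbb{Q}_v]\,a_v/[\mathbb{K}:\mathbb{Q}]$, where $v$ runs over the places of $\mathbb{K}$. The archimedean places have total weight one. We often omit the index $v$. Put $\kappa_v=4$ if $v$ is archimedean, and $\kappa_v=\max_{1\le k\le d}|k|_v^{-1}$ otherwise. Put
\[
 R_v=\kappa_v\max\{1,|\alpha|_v\mid f(\alpha)g(\alpha)=0\},\qquad H=\int\log R_v\ge1 .
\]
Let $M_v$ be the largest $v$-adic escape rate of a critical point of $f$ or $g$, and put $h=\int M_v$.

The periodic points, the critical points and the zeros of all iterates lie in $|z|\le R$. Consider this disc, enlarged to $|z|\le R+1$ if $v$ is archimedean. On it, $G\le2\log R$, the map $f$ is $R^{3d}$-Lipschitz, and $|f'(z)|\le R^{3d}|z-c|$ for each critical point $c$.

For $l=\sum_{k<n}l_kd^k$ with $0\le l_k<d$, put $e_l(z)=\prod_kf^k(z)^{l_k}$. This polynomial is monic of degree $l$. If $x$ is periodic and $|z-x|\le R^{-3Q}$, then $z,\dots,f^n(z)$ stay in the disc, so
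\begin{equation}\label{near}
 G(z)\le2d^{-n}\log R,\qquad|e_l(z)|\le R^{2Q}.
\end{equation}
We define $e_l^g$ in the same way from $g$. All determinants on $\mathcal{P}_D$ and $\mathcal{P}_{D_1}$ are computed in the basis $e_l(x)e_{l'}^g(y)$.

The next lemma is a form of Ingram's height comparison~\cite{In} with a polynomial constant.

\begin{lemma}\label{ht}
We have $H\le h+Q^3$.
\end{lemma}

\begin{proof}
At an archimedean place, \eqref{koebe} gives $G(0)\le M+\log2$, and then $R\le16e^M$.

Let $v$ be non-archimedean. Let $\rho$ be the diameter of the zero set of $f$, and $\delta$ the largest distance from a critical point to this set. We claim that $\rho\le\kappa^{d-1}\delta$. The zeros have at most $d-1$ distinct non-zero mutual distances. So if the claim fails, there is an open interval in $(\delta,\rho)$ which contains none of these distances and whose endpoints have ratio greater than $\kappa$. For $r$ in this interval and a zero $\alpha$, the Gauss norms on $|z-\alpha|\le r$ satisfy
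\[
 \kappa^{-1}\le r\|f'\|_r/\|f\|_r\le1 .
\]
The middle term is a monomial in $r$, so it is constant. Thus the disc contains one critical point fewer than it contains zeros. There are at least two such discs, and they contain all the critical points. This is a contradiction.

Let $r_0$ be the largest absolute value of a zero of $f$. Since $f$ is centered, $r_0\le\kappa\rho$. So some critical point $c$ has $|f(c)|\ge(r_0\kappa^{-d})^d$. If $r_0>\kappa^{2d}$, this exceeds $r_0>1$, and $G(c)\ge\log r_0-d\log\kappa$. The same holds for $g$. Hence $\log R\le M+(2d+1)\log\kappa$. Since $\int\log\kappa_v\le d\log d+\log4$, the lemma follows.
\end{proof}

We now use the energy method of Favre and Rivera-Letelier~\cite{FR}; see also~\cite{BR}. Put $\langle\rho,\rho'\rangle_v=\iint\log|z-z'|_v\,d\rho\,d\rho'$, on the Berkovich line if $v$ is non-archimedean. This form is negative semidefinite on measures of total mass zero with continuous potentials. The potential of $\mu$ is $G$, and $\langle\mu,\mu\rangle=0$. Let $[x]$ be the uniform measure on the circle of radius $R^{-5Q^2}$ about $x$, or the Dirac mass at the corresponding Berkovich point. For $X\subset\Fix(f^n)$, put
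\[
 [X]=\E_X[x],\qquad\mathcal{E}_v(X)=-\langle[X]-\mu,[X]-\mu\rangle_v\ge0 .
\]

\begin{lemma}\label{energy}
We have $\int\mathcal{E}_v(X)\le Q^3H/\#X$. For a critical point $c\notin X$ of $f$,
\[
 \E_X\int\log^+\frac{R^{-4Q^2}}{|x-c|}\ge\int G_v(c)-\frac{Q^3H}{\sqrt{\#X}} .
\]
\end{lemma}

\begin{proof}
For $x\ne x'$, we have
\[
 0\le\langle[x],[x']\rangle-\log|x-x'|\le\log^+\bigl(R^{-4Q^2}/|x-x'|\bigr),
\]
and $\langle[x],[x]\rangle=-5Q^2\log R$. The product formula and~\eqref{near} give $\int\mathcal{E}_v(X)\le5Q^2H/\#X+4H/d^n$. Similarly, $-\int\langle[c]-\mu,[c]-\mu\rangle\le Q^3H$. By the Cauchy--Schwarz inequality,
\[
 \int\bigl(\langle[X],\mu\rangle+\langle[c],\mu\rangle-\langle[X],[c]\rangle\bigr)\le Q^3H/\sqrt{\#X}.
\]
Since $\langle[X],\mu\rangle\ge0$ and $\langle[c],\mu\rangle\ge G(c)$, the product formula gives the second assertion.
\end{proof}

\subsection{The case $h\ge Q^{-b}$}
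Put $\eta=Q^{-b-4}$. By Lemma~\ref{ht}, some critical point $c$, say of $f$, satisfies $\int G_v(c)\ge h/(2d)\ge\eta H$. Let $\MM$ be the left $D$-free matching. For a critical point $c'$ of $g$, put
\[
 \gamma_v(x,y;c')=\log^+\frac{R^{-3Q-2}}{\max(|x-c|,|y-c'|)} .
\]

Let $(x,y)\in\MM$, and suppose that $|x-c|=\beta R^{-4Q^2}$ with $\beta<1$. Then
\[
 \prod_{j,c'}|y_j-c'|=|d|^{-n}|\lambda_f(x)|\le\beta R^{-4Q^2+4Q}.
\]
The product has at most $Q$ factors, so one of them is at most $\beta^{1/Q}R^{-3Q-2}$. Hence, at every place,
\[
 \log^+\bigl(R^{-4Q^2}/|x-c|\bigr)\le Q\sum_{j,c'}\gamma_v(x,y_j;c').
\]
By Lemma~\ref{energy}, there are $j$ and $c'$ with $\E_\MM\int\gamma_v(x,y_j;c')\ge\eta H/(2Q^2)$. We fix them. Each of these integrals is at most $\int\log^+|x-c|\le2H$. So the set $Z$ of points $z=(x,y_j)$ with
\begin{equation}\label{gcd}
 \int\gamma_v(z;c')\ge\eta H/(4Q^2)
\end{equation}
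has more than $\#\MM/D$ elements. By freeness, evaluations at points of $Z$ span the dual of $\mathcal{P}_D$.

We form an interpolation determinant. Put $m=\sqrt D=Q^{b+8}$. The $D$ Taylor coefficients at $(c,c')$ of order less than $m$ in each variable are independent linear forms on $\mathcal{P}_D$. Complete them to a basis of the dual by evaluations at $D^2-D$ points of $Z$, and let $\Delta\in\mathbb{K}^\times$ be the determinant.

Fix a place. The entries of the Taylor rows are at most $R^{4D}$. Those of the other rows are at most $R^{4Q}$ by~\eqref{near}. If $\gamma=\gamma_v(z;c')>0$, subtract from the row of $z$ the combination of Taylor rows given by the Taylor polynomial. The basis is bounded by $R^{4Q}$ on the polydisc of radius $R^{-3Q-1}$ about $(c,c')$. By Cauchy's estimates, the new entries are at most $R^{4Q}e^{-m\gamma}$. At archimedean places there is also a factor $(D^2)!\le e^{2QD^2}$. The product formula and~\eqref{gcd} now give
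\[
 0=\int\log|\Delta|\le10QD^2H-(D^2-D)\frac{m\eta H}{4Q^2}=10QD^2H-\frac{(D^2-D)Q^2H}{4}<0 .
\]
So this case does not occur.

\subsection{The case $h<Q^{-b}$}
Now $H\le2Q^3$. Call an archimedean place \emph{good} if $M_v\le D_1^{-2}$. The good places have total weight at least $1/2$.

Put $V_0=\frac12\log(1+|x|^2)+\frac12\log(1+|y|^2)$, and normalize $dd^c\log|z|=\delta_0$. Let $\mathcal{V}$ be the set of functions $V=V_0+\Theta$, where $\Theta$ is real, is supported in $|x|,|y|\le7$, and has $C^3$ norm at most a small absolute constant. The constant is chosen so that $dd^cV\ge\frac12dd^cV_0$. For $Z\subset\Fix(f^n)\times\Fix(g^n)$ and a good place $v$, put
\[
 \df_v(Z)=\max\Bigl\{0,\ \sup_{V\in\mathcal{V}}\bigl((\mu_f\otimes\mu_g)(V)-\E_ZV\bigr)\Bigr\}.
\]
The next lemma is a case of Yuan's equidistribution theorem~\cite{Yu} with constants polynomial in $Q$; compare Yap~\cite{Ya}. The proof adapts the treatment of Fekete points in~\cite{BBW} and Berman's local estimate~\cite{Bn}.

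\begin{lemma}\label{fekete}
If $Z$ is $D_1$-generic, then $\int_{\mathrm{good}}\df_v(Z)=O(\tau)$. The same holds with $(f,f)$ or $(g,g)$ in place of $(f,g)$.
\end{lemma}

\begin{proof}
Apart from at most $\#Z/D_1$ points, $Z$ is a disjoint union of sets of $D_1^2$ points with non-zero evaluation determinant on $\mathcal{P}_{D_1}$. As $\df_v$ is bounded and convex in the counting measure, we may assume that $Z$ is one such set, with determinant $\Delta$. Put $k=D_1-1$. By~\eqref{near}, $\log|\Delta|\le6QD_1^2\log R$ at every place. By the product formula, it is enough to prove that
\begin{equation}\label{det}
 \log|\Delta|\le kD_1^2\tau\bigl(\E_ZV-(\mu_f\otimes\mu_g)(V)+O(\tau)\bigr)
\end{equation}
at each good place and for each $V\in\mathcal{V}$.

Let $U$ be obtained from $G_f(x)+G_g(y)$ by radial mollification at scale $\tau^4$ in each variable. Then $U\ge G_f+G_g$ and $V-U=O(1)$. By~\eqref{beur}, $U=O(\tau^2)$ within distance $O(\tau^4)$ of $K(f)\times K(g)$.

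Put $W_t=(1-t)U+tV$, and let $\nu$ be the product Fubini--Study probability measure. Let $\mathcal{G}(t)$ be the Gram determinant of our basis in $L^2(e^{-2kW_t}\nu)$. By~\eqref{near} and the Bernstein--Walsh inequality, $\log\mathcal{G}(0)\le O(QD_1^2)$. Up to a constant factor, $\mathcal{G}(t)$ is the integral of the squared evaluation determinant against a product of copies of $e^{-2kW_t}\nu$. So $\log\mathcal{G}$ is convex, and
\begin{equation}\label{gram}
 \log\mathcal{G}(\tau)\le\log\mathcal{G}(0)+\tau(\log\mathcal{G})'(\tau)\le O(QD_1^2)-2k\tau\int_{\C^2}(V-U)\,\mathcal{B}\,d\nu .
\end{equation}
Here $\mathcal{B}=\sup|P|^2e^{-2kW_\tau}$ is the Bergman function, the supremum being taken over $P\in\mathcal{P}_{D_1}$ of norm one. The measure $\mathcal{B}\nu$ has mass $D_1^2$.

In the standard bounded charts of $\mathbb{P}^1\times\mathbb{P}^1$, the local weights of $W_\tau$ have $C^3$ norm $O(\tau^{-12})$, and their complex Hessians are bounded below by a constant multiple of $\tau$. On a ball of radius $k^{-2/5}$ about a given point, $kW_\tau$ therefore agrees with its Taylor polynomial of order two up to $O(\tau)$. Absorb the pluriharmonic part into $P$, and apply the submean inequality with the remaining Gaussian weight. The proportion of the Gaussian mass outside the ball is $O(\tau)$. We obtain
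\[
 \mathcal{B}\nu\le(1+O(\tau))\,k^2\,(dd^cW_\tau)^2/2 .
\]
The measure $(dd^cW_\tau)^2/2$ has mass one. So $\mathcal{B}\nu/D_1^2$ is within $O(\tau)$ of it in total variation, and hence within $O(\tau)$ of $(dd^cU)^2/2$. The latter is the mollification of $\mu_f\otimes\mu_g$. Thus the last integral in~\eqref{gram} is $D_1^2((\mu_f\otimes\mu_g)(V)+O(\tau))$.

Finally, Hadamard's inequality gives
\[
 |\Delta|^2\le\mathcal{G}(\tau)\prod_{z\in Z}\mathcal{B}(z)e^{2kW_\tau(z)},
\]
and $\mathcal{B}\le D_1^{O(1)}$. Together with~\eqref{gram}, this proves~\eqref{det}.
\end{proof}

Let $\MM$ be the left $D$-free matching. The sets $\{(x_0,y_j)\}$ are $D_1$-generic. So are the sets $\{(x_0,x_i)\}$ with $|i|\le n/2$ and $d^{|i|}\ge D_1$. Indeed, for such $i$ a non-zero element of $\mathcal{P}_{D_1}$ has at most $2D_1d^{n/2}$ zeros on the graph of $f^{|i|}$.

Apply Lemma~\ref{fekete} to these sets and Lemma~\ref{energy} to the sets $\{x_i\}$ and $\{y_j\}$. Do the same for the right $D$-free matching. We find one good place at which all the quantities $\df_v$ are $O(n\tau)$ and all the energies $\mathcal{E}_v$ are at most $D_1^{-2}$. We work at this place, and show that $\MM$ is left $\omega$-independent.

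For $\rho$ of mass zero and a compactly supported Lipschitz function $\phi$, we have (see~\cite{FR})
\begin{equation}\label{dir}
 |\rho(\phi)|\le\|\nabla\phi\|_{L^2}\,(-\langle\rho,\rho\rangle)^{1/2}.
\end{equation}
Hence the mean of $V_0$ over each of our generic sets is within $O(\tau)$ of its integral against the product of the equilibrium measures. Using both $V_0+\Theta$ and $V_0-\Theta$, we see that the corresponding error for $\Theta$ is $O(n\tau\|\Theta\|_{C^3})$. Extend $\theta,\theta'$ with compact support and mollify them at scale $\omega$. The error for $\theta(x)\theta'(y)$ is then $O(\omega+n\tau\omega^{-4})=O(\omega)$.

Since $-\langle\mu-\mu_s,\mu-\mu_s\rangle=s$, we may replace $\mu$ by $\mu_\ep$ at the cost of $O(\omega)$. This proves~\eqref{E1}. It also proves~\eqref{E2} when $d^{|i|}\ge D_1$. Indeed, $\theta(\Psi(\ep+\I\vartheta))$ has bounded $H^{1/2}$ norm by the area theorem, so the covariance of $\theta(\xi_0)$ and $\theta'(\xi_i)$ is $O(d^{-|i|/2})$.

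Let $i\ge0$ and $d^i<D_1$. The function $\phi=\theta\cdot(\theta'\circ f^i)$ has $\|\nabla\phi\|_{L^2}=O(D_1^{1/2})$, and $[x](\phi)=\phi(x)+O(\omega)$. By~\eqref{dir}, with $s=2D_1^{-2}$,
\[
 \E_\MM\phi(x_0)=\mu_s(\phi)+O(\omega)=\E\,\theta\bigl(\Psi(s+\I\vartheta)\bigr)\,\theta'\bigl(\Psi(d^is+\I d^i\vartheta)\bigr)+O(\omega).
\]
Now~\eqref{area} gives~\eqref{E2}. For negative $i$, use the set $\{x_i\}$ and exchange $\theta$ and $\theta'$.

In the same way, the other matching is right $\omega$-independent. This contradicts Proposition~\ref{analytic}. Hence Proposition~\ref{analytic} implies Proposition~\ref{key}.

\section{Proof of Proposition~\ref{analytic}: the analytic part}\label{sec7}

In this section, a quantity is called \emph{negligible} if its absolute value is at most $Q^C\omega^c$, where $C,c>0$ are absolute constants independent of $a$. The integer $a$ is chosen large in terms of the finitely many such constants below, and then $n$ is taken large.

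We first show that $f$ and $g$ are close to exceptional polynomials. This is a quantitative polynomial counterpart of Zdunik's theorem~\cite{Zd} on the variance of $\log|f'|$. By symmetry, it is enough to treat $f$. Let $\MM$ be left $\omega$-independent. Write
\[
 \log\bigl(e^{-t}\Psi'(t)\bigr)=\sum_{k\ge1}b_ke^{-kt}.
\]

\begin{lemma}\label{var}
We have $|b_m|\le Q^2e^{\ep m}$ for all $m$, and $b_m$ is negligible for $\omega^{-1/2}\le m\le\omega^{-1}$.
\end{lemma}

\begin{proof}
Put $\ell(z)=\log|f'(z)/d|=\sum_c\log|z-c|$, where $c$ runs over the critical points with multiplicity. Write
\begin{equation}\label{lk}
 \ell(\Psi(t))=(d-1)\re t+\re\sum_{k\ge1}l_ke^{-kt},\qquad l_k'=l_ke^{-\ep k}.
\end{equation}
From $f'(\Psi(t))\Psi'(t)=d\Psi'(dt)$ we get $l_k=b_{k/d}-b_k$, where $b_{k/d}=0$ if $d\nmid k$. By~\eqref{beur}, $|\Psi(t)-c|$ is at least a constant multiple of $\ep^2$ for $\re t\ge\ep$. Computing the Dirichlet integral of $\log(e^{-t}(\Psi(t)-c))$ by univalence, we find
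\begin{equation}\label{dirl}
 \sum_kk|l_k'|^2=O\bigl(d^2\log(1/\ep)\bigr)\le Q^3 .
\end{equation}
The covariance of $\ell(\xi_0)$ and $\ell(\xi_i)$ is $c_i=\frac12\re\sum_kl'_{kd^{|i|}}\overline{l'_k}$. Defining $c_i$ by this formula for all $i\in\Z$, we have
\begin{equation}\label{kubo}
 |c_i|\le Q^3d^{-|i|/2},\qquad\sum_{i\in\Z}c_i=\frac12\sum_{d\nmid k}\Bigl|\sum_{j\ge0}l'_{kd^j}\Bigr|^2 .
\end{equation}

Put $\eta=\omega^{1/4}$ and $\tilde\ell(z)=\sum_c\log\max(|z-c|,\eta)$, and define $\tilde\ell_g$ likewise from $g$. On $|z|\le6$ these functions are bounded by $Q^2$ and are $(d/\eta)$-Lipschitz. By~\eqref{beur},~\eqref{E1} and~\eqref{E2}, only a negligible proportion of the pairs in $\MM$ have some $x_i$ or $y_j$ within $\eta$ of a critical point. For all other pairs, $|\lambda_f(x)|=|\lambda_g(y)|$ says that
\[
 \sum_i\tilde\ell(x_i)=\sum_j\tilde\ell_g(y_j).
\]
Multiply this by $\tilde\ell(x_0)-\E\tilde\ell(\xi_0)$ and average over $\MM$. The right-hand side becomes negligible by~\eqref{E1}. By~\eqref{beur}, $\|\ell(\xi_0)-\tilde\ell(\xi_0)\|_{L^2}=O(d\eta^{1/4})$. So~\eqref{E2} shows that $\sum_{-n/2<i\le n/2}c_i$ is negligible. By~\eqref{kubo}, every sum $\sum_{j\ge0}l'_{kd^j}$ with $d\nmid k$ is negligible.

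Let $m=kd^p$ with $d\nmid k$. Then $b_m=-\sum_{j\le p}l_{kd^j}$, and~\eqref{dirl} gives the first assertion. It also gives
\[
 \sum_{j\le p}|l_{kd^j}-l'_{kd^j}|\le Q^2(e^{\ep m}-1),\qquad\sum_{j>p}|l'_{kd^j}|\le Q^2m^{-1/2},
\]
and the second assertion follows.
\end{proof}

\begin{lemma}\label{band}
There is a negligible $\sigma\ge\ep$ such that $\Psi(t)-e^t-\psi_1e^{-t}$ is negligible for $\re t\ge2\sigma$.
\end{lemma}

\begin{proof}
Choose a negligible $\alpha\ge\omega^{1/8}$ with $|b_m|\le\alpha^2$ for $\omega^{-1/2}\le m\le\omega^{-1}$. Let $J$ be minimal with $d^J\ge\omega^{-1/2}$, and put
\[
 u(z)=\sum_{j=1}^Jd^{-j}\sum_c\log|z-f^j(c)|=\sum_{j=1}^Jd^{-j}\sum_{f^j(w)=z}\ell(w).
\]
This is the potential of a positive measure of mass less than one. The measure has at most $Q$ atoms, and they lie in $\{G\le d^JM\}$, where $d^JM<\alpha$. Averaging~\eqref{lk} over preimages gives
\[
 u(\Psi(t))=\log|\Psi'(t)|-d^{-J}\re t-\re\sum_kb_{kd^J}e^{-kt}\qquad(\re t>d^JM).
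\]
Let $\re t\ge\alpha$. The terms with $kd^J\le1/\omega$ contribute $O(\alpha)$. The others have $k>\omega^{-1/2}/d$ and are bounded by $Q^2e^{-k\alpha/2}$. Hence
\begin{equation}\label{flat}
 \log|\Psi'(t)|-u(\Psi(t))=O(\alpha)\qquad(\alpha\le\re t\le1).
\end{equation}
In particular, $\Psi'=O(1)$ in this strip.

Choose $\Lambda=d^p$ with $\alpha^{-1/4}\le\Lambda<d\alpha^{-1/4}$, and put $\sigma=\Lambda^{-1/2}$. Then $\sigma/\Lambda\ge2\alpha$. By~\eqref{beur}, there is $t_0$ with $\re t_0=\sigma/\Lambda$ such that $z_0=\Psi(t_0)$ is at distance at least $Q^{-3}$ from all the atoms. Put $\beta=\Psi'(t_0)$. By~\eqref{flat}, $1/\beta=O(Q^3)$. Within distance $Q^{-3}/2$ of $z_0$ we have $|\nabla u|\le2Q^3$.

The left-hand side of~\eqref{flat} is harmonic, so its gradient is $O(1)$ on the line $\re t=\re t_0$. Hence $\Psi''/\Psi'=O(Q^3)$ at $t_0+\I y/\Lambda$ for real $|y|\le2Q$, and
\begin{equation}\label{line}
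 \Psi(t_0+\I y/\Lambda)=z_0+\beta s(y)/\Lambda,\qquad s(y)=\I y+O(Q^8/\Lambda).
\end{equation}

Consider the polynomial $F(s)=f^p(z_0+\beta s/\Lambda)$. We have $|\nabla G(\Psi(t))|=1/|\Psi'(t)|$. So by~\eqref{flat}, the function $\max(G,\alpha)$ is $(1.1/|\beta|)$-Lipschitz within distance $O(Q/\Lambda)$ of $z_0$. Since $G=\sigma/\Lambda$ at the points~\eqref{line}, we get $G(F(s))\le1+1.1|\re s|$ for $|\re s|,|\operatorname{Im}s|\le2Q$. By~\eqref{koebe},
\begin{equation}\label{type}
 F(s)=O\bigl(e^{1.1|\re s|}\bigr)\qquad(|\re s|,|\operatorname{Im}s|\le2Q).
\end{equation}
Moreover, $F(s(y))=\Psi(\Lambda t_0+\I y)$. So Cauchy's estimate gives
\begin{equation}\label{app}
 F(\I y)=\Psi(\Lambda t_0+\I y)+O(Q^8/\Lambda)\qquad(|y|\le Q).
\end{equation}

For $k\ge2$, integrate $F(s)e^{ks+s^2/Q}$ from $-\I Q$ to $\I Q$. Replace this segment by the other three sides of the rectangle $-Q/2\le\re s\le0$, $|\operatorname{Im}s|\le Q$. By~\eqref{type}, the integral is $O(Qe^{-Q/5})$. On the other hand, by~\eqref{app} and the Fourier transform of the Gaussian, it equals
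\[
 \I\sqrt{\pi Q}\,\bigl(\psi_ke^{-k\Lambda t_0}+O(e^{-Q/4}+Q^8/\Lambda)\bigr).
\]
Since $\re(\Lambda t_0)=\sigma$, we obtain $|\psi_k|e^{-k\sigma}=O(Q^8/\Lambda)$. Therefore $\sum_{k\ge2}|\psi_k|e^{-2k\sigma}=O(Q^8\sigma)$.
\end{proof}

We now translate this into information about $f$. Define the Dickson polynomials by $\mathcal{D}_0=1$ and $\mathcal{D}_m(w+c/w)=w^m+c^mw^{-m}$ for $m\ge1$, where $c$ is any number with $c-\psi_1$ negligible. Write $f=\mathcal{D}_d+\sum_{m<d}\alpha_m\mathcal{D}_m$.

By~\eqref{koebe},~\eqref{beur} and Cauchy's estimate, $f'=O(d^2)$ within distance $d^{-2}$ of $\{G=1/d\}$. So Lemma~\ref{band} shows that $f(w+c/w)-w^d-cw^{-d}$ is negligible on $|w|=e^{1/d}$. Comparing Laurent coefficients, we see that all the $\alpha_m$ and $c^d-c$ are negligible. Applying this first to $c=\psi_1$, we find that we may take $c=0$ or $c^{d-1}=1$. Hence, by~\eqref{area}, one of the following holds.

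\smallskip
\emph{Power type} ($c=0$). We have $f=z^d+\sum_{k=2}^da_kz^{d-k}$, where $\delta_f:=\max|a_k|$ is negligible. Up to a negligible error in $L^2$, $\xi_i=e^{\I d^{n+i}\vartheta}$.

\smallskip
\emph{Chebyshev type} ($c^{d-1}=1$). After conjugation by $\sqrt c\,z$, the difference $f-T$ is negligible on $[-2,2]$, where $T=\pm T_d$. Every point of $K(f)$ is at negligible distance from $[-2,2]$. After a shift of $\vartheta$, we have $\xi_i=\pm2\cos(d^{n+i}\vartheta)$ up to a negligible error in $L^2$. The map $T$ sends $\{-2,2\}$ into itself with derivative $\pm d^2$. So $f$ acts in the same way on two points at negligible distance from $\pm2$. After a further negligible affine conjugation, we can therefore write
\[
 f=T+\delta_fp,\qquad p(\pm2)=0,\qquad\max_{T'(z)=0}|p(z)|=1,
\]
where $\deg p\le d$ and $\delta_f\ge0$ is negligible.

\smallskip
The same alternatives hold for $g$. With these models for $\xi_i$ and $\xi'$, the errors in~\eqref{E1} and~\eqref{E2} remain negligible for test functions whose bounds and Lipschitz constants are $Q^{O(1)}$. It remains to prove $\delta_f=\delta_g=0$.

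\subsection*{The two types agree}
Let $f$ be of power type. It maps $|z|\le1-1/d$ into the interior of this disc, and points with $|z|\ge1+1/d$ escape. On the annulus in between,
\begin{equation}\label{pow}
 \log\Bigl|\frac{zf'(z)}{d\,f(z)}\Bigr|=-\re\sum_{k=2}^d\frac kd\,a_kz^{-k}+O(d^2\delta_f^2).
\end{equation}
So exactly one point of $\Fix(f^n)$ is not repelling. The same is then true for $g$, and that point $z$ must be fixed by $g$.

Suppose that $g$ is of Chebyshev type. The identity
\begin{equation}\label{cheb}
 T'(z)^2(z^2-4)=d^2(T(z)^2-4)
\end{equation}
then shows that $z^2-4$ is negligible. But this makes $|g'(z)|$ close to $d^2$, a contradiction. Hence $f$ and $g$ have the same type.

By symmetry, we may assume that $\delta:=\delta_f\ge\delta_g$ and that $\MM$ is left $\omega$-independent. Suppose that $\delta>0$.

\subsection*{Power type}
On the annulus, put $\theta_f(z)=\delta^{-1}\re\sum_k(k/d)a_kz^{-k}$. Define $\theta_g$ from $g$ with the same $\delta$. Both functions extend to $|z|\le6$ with bounds and Lipschitz constants $O(d^2)$. By~\eqref{pow}, the difference
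\[
 \sum_i\theta_f(x_i)-\sum_j\theta_g(y_j)
\]
is negligible for all but at most two pairs in $\MM$. Multiply it by $\theta_f(x_0)$ and average.

On the unit circle, $\theta_f$ involves only the frequencies $\pm2,\dots,\pm d$. So it has mean zero and is orthogonal to $\theta_f(z^{d^i})$ for $i\ge1$. By~\eqref{E1} and~\eqref{E2}, its mean square on the circle is therefore negligible. But this mean square is at least $2/d^2$, a contradiction.

\subsection*{Chebyshev type}
Put $p_1=(2Tp+\delta p^2)/(z^2-4)$, which is a polynomial. By~\eqref{cheb},
\[
 Y_f(z):=\frac{f'(z)^2(z^2-4)}{d^2(f(z)^2-4)}=1+\delta\,\frac{2T'p'+\delta p'^2-d^2p_1}{T'^2+\delta d^2p_1}.
\]
Define $Y_g$ in the same way. For $(x,y)\in\MM$ with $x,y\ne\pm2$, we have
\begin{equation}\label{prod}
 \prod_iY_f(x_i)=\lambda_f(x)^2/d^{2n}=\prod_jY_g(y_j).
\end{equation}

Let $\mathcal{C}$ be the critical set of $T_d$, and choose $c_*\in\mathcal{C}$ with $|p(c_*)|=1$. We work in the $d^{-2}$-neighborhood of $[-2,2]$. Interpolation at $\mathcal{C}\cup\{\pm2\}$ gives $p=O(d)$. By Markov's inequality, $p'$ and $p_1$ are $O(d^3)$, and $T''=O(d^4)$. So the numerator above is $O(d^5)$, and its derivative is $O(d^7)$. At $c_*$ it has absolute value at least one. The formula $T_d'(2\cos\vartheta)=d\sin d\vartheta/\sin\vartheta$ shows that $|T'(z)|$ is at least a constant multiple of $\mathrm{dist}(z,\mathcal{C})$. With $\eta=Q^{-15}$ and $\eta'=Q^{-6}$, we conclude that
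\begin{equation}\label{size}
\begin{aligned}
 &|Y_f(z)-1|\ge\delta Q^{21}&&\text{if }|z-c_*|\le\eta,\\
 &|Y_f(z)-1|+|Y_g(z)-1|=O(\delta Q^{17})&&\text{if }\mathrm{dist}(z,\mathcal{C})\ge\eta' .
\end{aligned}
\end{equation}

Let $r\le2\eta'$. If $2\cos\vartheta$ is within $r$ of $\mathcal{C}$, then $\vartheta$ lies in the union $S_r$ of the intervals of radius $O(dr)$ about the points $\pi k/d$ with $d\nmid k$. The set $S_r$ occupies a proportion $O(d^2r)$ of every interval centered at a point of $\pi\Z$. For $i\ge1$, multiplication by $d^i$ maps each component of $S_r$ onto such an interval. Hence, in the Chebyshev model and for $i\ne0$, the event
\[
 |\xi_0-c_*|\le\eta\quad\text{and}\quad\mathrm{dist}(\xi_i,\mathcal{C})\le2\eta'
\]
has probability $O(d^4\eta\eta')$. The same bound holds if $\xi_i$ is replaced by an independent copy of $\xi'$.

Take cut-off functions $\theta,\theta'$ with values in $[0,1]$ and Lipschitz constants $Q^{O(1)}$ as follows. The function $\theta$ equals one within $\eta/2$ of $c_*$ and vanishes beyond distance $\eta$. The function $\theta'$ equals one within $\eta'$ of $\mathcal{C}$ and vanishes beyond distance $2\eta'$. In the model, $\E\,\theta(\xi_0)\ge\eta/10$. By~\eqref{E1} and~\eqref{E2}, and since $nd^4\eta'\le Q^{-2}$,
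\[
 \E_\MM\Bigl[\theta(x_0)\Bigl(1-\sum_{i\ne0}\theta'(x_i)-\sum_j\theta'(y_j)\Bigr)\Bigr]\ge\eta/20 .
\]
As $\#\MM\ge1/\omega$, there is a pair with $x,y\ne\pm2$ such that $|x_0-c_*|\le\eta$, while all other $x_i$ and all $y_j$ are at distance at least $\eta'$ from $\mathcal{C}$. For this pair, \eqref{prod} and the second line of~\eqref{size} give $Y_f(x_0)=1+O(\delta Q^{18})$. This contradicts the first line of~\eqref{size}.

\smallskip
Thus $\delta_f=\delta_g=0$, and $f$ and $g$ are exceptional. This completes the proof of Proposition~\ref{analytic}, and hence the proofs of Proposition~\ref{key} and of Theorems~\ref{thm1} and~\ref{thm2}.

\end{document}
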